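\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}

\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\gD}{\mathfrak{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Subfields and untilts of $\Cp^\flat$}
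\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the untilts of $\Cp^\flat$, that is, the residue fields of the Fargues--Fontaine curve, up to isomorphism. Apart from $\Cp$, they come from the points of type 4 and infinite conductor on the Berkovich line, and their isomorphism classes are Galois orbits of lines in explicit vector spaces. The classification rests on a Galois correspondence: the complete algebraically closed subfields of $\Cp^\flat$ are exactly the fixed fields of the upper ramification groups of $\Qp$. We also show that a non-canonical point of the curve has residue field $\Cp$ if and only if no ramification group fixes it. Over any ground field of positive residual characteristic, we prove that the complete algebraically closed subextensions of $\wh{k(x)^a}/k$ form a real interval, which answers a question of Temkin, and we find a complete numerical invariant of non-invertible endomorphisms.
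\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some history}
The field $\Cp$ has no proper complete algebraically closed subfields. Its tilt $F=\Cp^\flat\simeq\wh{\Fp((t))^a}$ has infinitely many. This was discovered by Matignon and Reversat \cite[Th\'eor\`eme~2]{MR}, who constructed non-invertible endomorphisms of the fields $\wh{k(x)^a}$ in positive residual characteristic.

The phenomenon reappeared in $p$-adic Hodge theory. By an \emph{untilt} of $F$ we mean a perfectoid field $C$ of characteristic zero such that $C^\flat\simeq F$ as topological fields. The untilts are the residue fields of the closed points of the Fargues--Fontaine curve $X$ of $F$. Fargues and Fontaine asked whether all of them are isomorphic to $\Cp$, see \cite[Remark~2.24]{FF14}, and Kedlaya and Temkin \cite{KT} found one that is not. For the completed perfection of $\Fp((t))$, Kartas \cite{Kar} obtained continuum many untilts by distinguishing their algebraic parts. That invariant gives nothing for $F$, whose untilts are all algebraically closed.

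The first structural result is due to Temkin \cite[\S5.3]{Tem}: for $K=\wh{k(x)^a}$, the subfields of the form $\wh{k(y)^a}$ are totally ordered by inclusion. His paper is the starting point of ours.

\subsection{Motivation}

\subsubsection{Subfields}
Temkin asks in \cite[\S5.3]{Tem} what this ordered set $S_{K/k}$ is, and suggests in \cite[\S1.2]{Tem} that the extensions $K/\wh{k(y)^a}$ might have useful numerical invariants. One would also like to know why these subfields exist. In \cite{KT} and \cite{Tem} they arise from constructions with many choices and are viewed as pathologies.

\subsubsection{Untilts}
The counter-example of \cite{KT} leaves the underlying problem open. Which fields are untilts of $F$, when are two of them isomorphic, and at which points of $X$ is the residue field $\Cp$? It is suggested in \cite[\S1.2]{Tem} that a classification may be out of reach. Our main goal is to answer these three questions.

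\subsection{The results and the plan of the paper}

\subsubsection{The chain of subfields}
Let $k$ be complete, algebraically closed and of residual characteristic $p>0$, and let $K=\wh{k(x)^a}\ne k$ be non-trivially valued. We prove in Theorem~\ref{intervalth} that $L\mapsto\dist(x,L)$ identifies the set of complete algebraically closed intermediate fields with the real interval $[0,\dist(x,k)]$.

\subsubsection{Extensions of type 4}
In \S\ref{type4sec} we classify the immediate extensions $\wh{L(z)^a}$ of a complete algebraically closed field $L$. The first invariant is the radius $\rho=\dist(z,L)$, which is well defined up to $|L^\times|$ and $p$-th powers. The extensions of a given radius correspond to the lines in a vector space $V_\rho(L)$, made of the sequences that are Cauchy up to an error $\rho$, see Theorem~\ref{type4th}. It follows that the radius is a complete invariant of a non-invertible endomorphism of $K$, up to composing with automorphisms on both sides (Theorem~\ref{endth}).

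\subsubsection{Ramification groups}
Let $G=\Gal(\Qp^a/\Qp)$, let $G^s$ be the ramification groups in the upper numbering, and set $G^\infty=1$. Our first main result is Theorem~\ref{galoisth}:
\begin{quote}
\emph{The complete algebraically closed subfields of $F=\Cp^\flat$ are precisely the fields $F_s=F^{G^s}$ with $0\le s\le\infty$, and these are pairwise distinct.}
\end{quote}
Thus, the subfields of Matignon and Reversat are the ramification filtration of $\Qp$ seen through the tilt.

\subsubsection{Untilts}
Let $V_\rho^\fin\subset V_\rho=V_\rho(\Cp)$ consist of the classes of sequences fixed by some $G^s$ with $s<\infty$. Our second main result is Theorem~\ref{untiltth}:
\begin{quote}
\emph{The set of isomorphism classes of untilts of $\Cp^\flat$ is}
$$\{\Cp\}\ \sqcup\ \coprod_\rho\big(\bfP(V_\rho)\smallsetminus\bfP(V_\rho^\fin)\big)/G,$$
\emph{where $\log_p\rho$ runs through $\bfR/(\bfQ\rtimes p^\bfZ)$. Each term is non-empty.}
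\end{quote}
In particular, there are continuum many untilts. Theorem~\ref{curveth} locates them on the curve: a closed point other than the canonical one has residue field isomorphic to $\Cp$ if and only if it is not fixed by any $G^s$ with $s<\infty$.

\subsubsection{Sources of the arguments}
We use the perturbation method and the total ordering from \cite{Tem}, as well as the theorem of Matignon--Reversat. Lemma~\ref{deplem} is a two-variable version of Kaplansky's study of polynomials along pseudo-Cauchy sequences \cite{Kap}. The towers in Lemma~\ref{lowerlem} are modelled on those of \cite[\S5.1]{Tem}, except that we keep the ramification bounded, and the limit taken there imitates the field of norms of Fontaine and Wintenberger. Differentials enter Lemma~\ref{upperlem} in the spirit of \cite{Fon} and \cite{KT}. Lemma~\ref{tatelem} adapts the trace argument of \cite[\S3]{Tat}. Our results contradict a criterion stated in \cite{SK}, and Remark~\ref{tiltrem} gives a direct counter-example to it.

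\section{The chain of subfields}

\subsection{Terminology}

\subsubsection{Closed fields}
An \emph{analytic field} is a field $K$ complete with respect to a non-archimedean real valuation. We write $K^\circ$, $K^{\circ\circ}$ and $\wt K$ for its valuation ring, maximal ideal and residue field. The residual characteristic is always $p>0$, and embeddings are isometric unless we speak of topological fields. For brevity, an algebraically closed analytic field is called a \emph{closed field}.

Let $K/k$ be an extension of closed fields. The set of closed intermediate fields is denoted $S_{K/k}$. For $z\in K$, the smallest one containing $z$ is $\wh{k(z)^a}$, and the \emph{radius} of $z$ is $r_k(z)=\inf_{c\in k}|z-c|$. We say that $K/k$ is \emph{one-dimensional} if $K$ is non-trivially valued and $K=\wh{k(x)^a}$ for some $x\notin k$. Such an $x$ is a \emph{generator}. A one-dimensional extension is \emph{of type 4} if it is immediate.

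\subsubsection{Standard facts}\label{standardsec}
For $z\notin k$, the extension $\wh{k(z)^a}/k$ is immediate if and only if the infimum defining $r_k(z)$ is not attained, see \cite[\S1.4.4]{Ber}. The invariant $\mathrm{tr.deg}(\wt K/\wt k)+\dim_\bfQ(|K^\times|/|k^\times|)$ is additive in towers of closed fields and vanishes exactly on immediate extensions. It is at most 1 on one-dimensional extensions by Abhyankar's inequality.

\subsubsection{Two known theorems}\label{knownsec}
Let $K/k$ be one-dimensional. We will use the following results.
\begin{itemize}
\item[(T)] For $y,z\in K$, either $y\in\wh{k(z)^a}$ or $z\in\wh{k(y)^a}$, see \cite[\S3.2 and \S5.3]{Tem}. Hence $S_{K/k}$ is totally ordered by inclusion.
\item[(MR)] $K$ is $k$-isomorphic to a proper subfield of itself, see \cite[Th\'eor\`eme~2]{MR} and \cite[\S5.2]{Tem}.
\end{itemize}

\subsection{Radii}

\subsubsection{Perturbations}
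We need the perturbation lemma of \cite[\S3.1]{Tem} in the following form.

\begin{lem}\label{pertlem}
Let $K/k$ be an extension of closed fields.

(i) If $z,z'\in K$ and $|z-z'|<r_k(z)$, then there is a $k$-isomorphism $\wh{k(z)^a}\simeq\wh{k(z')^a}$ taking $z$ to $z'$.

(ii) If $K/k$ is one-dimensional, then every $y\in K\smallsetminus k$ is a limit of generators, and $\wh{k(y)^a}$ is $k$-isomorphic to $K$.
\end{lem}
\begin{proof}
(i) We have $|z-c|=|z'-c|$ for all $c\in k$. Since polynomials over $k$ split, $k(z)\simeq k(z')$ as valued fields, and this extends to the completed algebraic closures.

(ii) If $x$ is a generator then so is every element of $k(x)^a\smallsetminus k$. Approximate $y$ by such elements and apply (i).
\end{proof}

\subsubsection{Strict monotonicity}
Enlarging the ground field inside a one-dimensional extension decreases the radius of every element.

\begin{lem}\label{strictlem}
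Let $K/k$ be one-dimensional and let $k\ne L\in S_{K/k}$. Then $K/L$ is immediate, and $r_L(z)<r_k(z)$ for all $z\in K\smallsetminus k$.
\end{lem}
\begin{proof}
By Lemma~\ref{pertlem}(ii) there is a $k$-embedding $\phi\colon K\to L$. If $K/k$ is immediate then so is $K/L$. Otherwise $L/k$ is not immediate either, and $K/L$ is immediate by \S\ref{standardsec}.

For $c\in k$ we have $|\phi(z)-c|=|z-c|$, hence $|z-\phi(z)|\le r_k(z)$. If $z\in L$ there is nothing to prove. Otherwise $r_L(z)$ is not attained, so $r_L(z)<|z-\phi(z)|$.
\end{proof}

\subsubsection{A converse}
A drop of the radius forces an inclusion of fields.

\begin{lem}\label{absorblem}
Let $L/k$ be one-dimensional, let $l\in S_{L/k}$, and let $z$ be an element of a closed extension of $L$. If $r_L(z)<r_l(z)$ then $l\subseteq\wh{k(z)^a}$.
\end{lem}
\begin{proof}
Choose $c\in L$ with $|z-c|<r_l(z)$. Then $c\notin l$, so $l\subseteq\wh{k(c)^a}$ by (T). Now apply an $l$-isomorphism $\wh{l(c)^a}\simeq\wh{l(z)^a}$ taking $c$ to $z$.
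\end{proof}

\subsection{The structure of $S_{K/k}$}

\begin{theor}\label{intervalth}
Let $K/k$ be one-dimensional with a generator $x$. Then $L\mapsto r_L(x)$ is an order-reversing bijection from $S_{K/k}$ onto $[0,r_k(x)]$. Every $L\ne k$ in $S_{K/k}$ is $k$-isomorphic to $K$.
\end{theor}
\begin{proof}
If $L\subsetneq L'$ then $r_{L'}(x)<r_L(x)$ by Lemma~\ref{strictlem} applied to $K/L$. So the map is injective by (T).

The endpoints are attained by $K$ and $k$. Let $0<\rho<r_k(x)$, and choose numbers $r_k(x)=\rho_0>\rho_1>\dots$ tending to $\rho$. By (MR) there is a chain $K=L_0\subsetneq L_1\subsetneq\dots$ of fields $k$-isomorphic to $K$. Let $L$ be the completion of its union. Translating and rescaling an element of $L_{n+1}\smallsetminus L_n$ by elements of $L_n$, we find $b_n\in L_{n+1}$ such that
$$\rho_{n+1}<r_{L_n}(b_n)\le|b_n|<\rho_n.$$
Set $c_n=x+b_0+\dots+b_{n-1}\in L_n$. The discs with centers $c_n$ and radii $\rho_n$ are nested, so some closed extension of $L$ contains an element $z$ with $|z-c_n|\le\rho_n$ for all $n$. Then
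$$r_{L_n}(z)=r_{L_n}(c_{n+1})=r_{L_n}(b_n),$$
and these numbers decrease strictly to $\rho$. Hence $r_L(z)=\rho$, and Lemma~\ref{absorblem} shows that $\wh{k(z)^a}$ contains every $L_n$. Therefore it contains $L$. Since $|z-x|<r_k(x)$, there is a $k$-isomorphism $\wh{k(z)^a}\simeq K$ taking $z$ to $x$. The image $L'$ of $L$ satisfies $r_{L'}(x)=\rho$.

Finally, let $k\neq L\in S_{K/k}$. Choose $l_n\subsetneq L$ in $S_{K/k}$ such that $r_{l_n}(x)$ tends to $r_L(x)$. The field $L$ is non-trivially valued, so each $l_n$ is nowhere dense in it. By Baire's theorem some $y\in L$ lies in no $l_n$. Then $\wh{k(y)^a}$ contains all $l_n$ by (T), and hence equals $L$ by the injectivity. It remains to apply Lemma~\ref{pertlem}(ii).
\end{proof}

In particular, our $S_{K/k}$ is the set considered in \cite{Tem}. We can also say exactly when the topological transcendence degree fails to add up in a tower of two one-dimensional extensions.

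\begin{cor}\label{towercor}
Let $L/k$ and $K/L$ be one-dimensional, and let $z$ be a generator of $K/L$. Then $K/k$ is one-dimensional if and only if $r_l(z)>r_L(z)$ for every $l\ne L$ in $S_{L/k}$.
\end{cor}
\begin{proof}
The condition is necessary by Lemma~\ref{strictlem} applied to $K/l$. If it holds, then $\wh{k(z)^a}$ contains every $l\ne L$ by Lemma~\ref{absorblem}. The union of these fields is dense in $L$ by Theorem~\ref{intervalth}, hence $\wh{k(z)^a}=K$.
\end{proof}

\section{Extensions of type 4}\label{type4sec}
In this section $L$ is a non-trivially valued closed field, of characteristic $0$ or $p$.

\subsection{The spaces $V_\rho$}

\subsubsection{Definition}
Let $\rho>0$. A sequence $(c_n)$ in $L$ is \emph{$\rho$-Cauchy} if $\limsup_{m,n\to\infty}|c_m-c_n|\le\rho$. An element $z$ of an extension of $L$ is a \emph{$\rho$-limit} of it if $\limsup|z-c_n|\le\rho$. Define
$$V_\rho=V_\rho(L)=\{\rho\text{-Cauchy sequences}\}/\{\text{sequences with a $\rho$-limit in }L\}.$$
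The non-zero elements of this group are the points of type 4 and radius $\rho$ on the Berkovich line, up to translation. Multiplication by $a\in L^\times$ maps $V_\rho$ to $V_{|a|\rho}$. The ring $L^\circ$ also acts on $V_\rho$ itself, and $L^{\circ\circ}$ acts by zero. So $V_\rho$ is an $\wt L$-vector space.

\subsubsection{Classes of elements}\label{classsec}
Let $K/L$ be an immediate extension of closed fields. An element $z\in K$ with $r_L(z)\le\rho$ is a $\rho$-limit of a sequence in $L$, and the class $[z]_\rho\in V_\rho$ of this sequence depends only on $z$. These classes form an $\wt L$-subspace $V_\rho(K/L)$. Since non-zero radii are not attained,
\begin{equation}\label{nonzeroeq}
[z]_\rho\ne0\iff|z-c|>\rho\text{ for all }c\in L\iff r_L(z)=\rho.
\end{equation}

Let $(c_n)$ represent a class $w\ne0$. For $c\in L$, the sequence $|c_n-c|$ is eventually constant and larger than $\rho$. So $|f(z)|=\lim|f(c_n)|$ defines a valuation on $L(z)$, the extension $\wh{L(z)^a}/L$ is of type 4, and $[z]_\rho=w$. If $z'$ is any other element of class $w$, then a translate of $z'$ is a $\rho$-limit of $(c_n)$ and defines the same valuation. Hence $\wh{L(z')^a}$ is $L$-isomorphic to $\wh{L(z)^a}$.

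\subsubsection{Frobenius}
Call a $\rho$-Cauchy sequence \emph{small} if $|p|\limsup|c_n|^p<\rho^p$. Subtracting a term with a large index, one sees that each class has a small representative. The inequality
$$|(a\pm b)^p-(a^p\pm b^p)|\le|p|\max(|a|,|b|)^p$$
shows that raising small sequences to the $p$-th power gives a well-defined additive map $\varphi\colon V_\rho\to V_{\rho^p}$. It satisfies $\varphi a=a^p\varphi$. The same inequality gives $[z^p]_{\rho^p}=\varphi[z]_\rho$ when $r_L(z)\le\rho$ and $|p||z|^p<\rho^p$.

\subsubsection{Isogenies}
An \emph{isogeny from $\rho$ to $\mu$} is a non-zero polynomial $P=\sum_ma_mT^{p^m}$ over $L$ such that $|a_m|\rho^{p^m}=\mu$ whenever $a_m\ne0$. It induces the map $\sum a_m\varphi^m\colon V_\rho\to V_\mu$, also denoted $P$. By the previous paragraph there is $\eps>0$, depending on $P$ and $\rho$, such that
\begin{equation}\label{isogeq}
r_L(P(z))\le\mu\ \text{ and }\ [P(z)]_\mu=P[z]_\rho\qquad\text{if }r_L(z)\le\rho\text{ and }|z|<\rho+\eps.
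\end{equation}

\begin{lem}\label{isoglem}
Let $K/L$ be an immediate extension of closed fields. Then an isogeny $P$ from $\rho$ to $\mu$ maps $V_\rho(K/L)$ bijectively onto $V_\mu(K/L)$.
\end{lem}
\begin{proof}
After a translation, any element of radius at most $\rho$ satisfies the assumptions of \eqref{isogeq}. So $P$ maps the first space to the second. Let $aT^q$ be the leading term of $P$. Factoring $P-b$ for $b\in L$, we obtain
\begin{equation}\label{factoreq}
r_L(P(z))\ge|a|\,r_L(z)^q\qquad\text{for all }z\in K.
\end{equation}
Since $|a|\rho^q=\mu$, injectivity follows from \eqref{nonzeroeq}. A class in $V_\mu(K/L)$ has a representative $y$ with $|y|<|a|(\rho+\eps)^q$. Considering the product of the roots of $P(T)-y$, we find a root $z\in K$ with $|z|<\rho+\eps$. Then $r_L(z)\le\rho$ by \eqref{factoreq}, and $P[z]_\rho=[y]_\mu$ by \eqref{isogeq}.
\end{proof}

\subsubsection{Scalars}\label{scalarsec}
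Each class lies in some $V_\rho(K/L)$, so isogenies also induce bijections $V_\rho\to V_\mu$. In particular, all non-zero elements of the twisted polynomial ring $\wt L[\varphi]$ act bijectively on $V_1$ and on $V_1(K/L)$. This ring is an Ore domain, so both are vector spaces over its skew field of fractions $\wt L(\varphi)$.

Write $\rho\sim\rho'$ if $\rho'\in|L^\times|\rho^{p^n}$ for some $n\in\bfZ$. Call $\rho$ \emph{normalized} if $\rho=1$ or $\rho\notin|L^\times|$. Each equivalence class contains a normalized number. Set $D_1=\wt L(\varphi)$, and $D_\rho=\wt L$ for $\rho\notin|L^\times|$. We denote by $\bfP(V_\rho)$ the set of $D_\rho$-lines in $V_\rho$.

\subsection{Classification}

\subsubsection{Linearization}
The key point is that an algebraic relation between two elements forces a linear relation between their classes.

\begin{lem}\label{deplem}
Let $K/L$ be an immediate extension of closed fields. Assume that $x_1,x_2\in K\smallsetminus L$ are algebraically dependent over $L$, and set $\rho_i=r_L(x_i)$ and $w_i=[x_i]_{\rho_i}$. Then there are $\mu>0$ and isogenies $P_i$ from $\rho_i$ to $\mu$ such that $P_1w_1=P_2w_2$.
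\end{lem}
\begin{proof}
Assume that no such relation exists. We use multi-indices, with $x=(x_1,x_2)$ and $\rho=(\rho_1,\rho_2)$. For $f\in L[T_1,T_2]$ write $f(T+H)=\sum_If_I(T)H^I$, and set
$$\mu(f)=\max_{I\ne0}|f_I(x)|\rho^I.$$
We will show by induction on the total degree that $|f(x)|>\mu(f)$ for every $f\ne0$. This contradicts the algebraic dependence. For constants the claim is clear. Let $f$ be non-constant. Then $\mu=\mu(f)>0$, because some $f_I$ with $I\neq0$ is a non-zero constant. Let $\Sigma$ be the set of $N\ne0$ at which the maximum is attained.

Each $N\in\Sigma$ is of the form $(p^m,0)$ or $(0,p^m)$. Indeed, otherwise there is $I\le N$, different from $0$ and $N$, such that $\binom NI$ is prime to $p$. Since $(f_I)_{N-I}=\binom NIf_N$, we have $f_I\ne0$, and the induction assumption gives $|f_I(x)|>|f_N(x)|\rho^{N-I}$. This contradicts the maximality at $N$.

As $K/L$ is immediate, for $N\in\Sigma$ there is $a_N\in L$ with $|f_N(x)-a_N|<|f_N(x)|$. Then $\sum_{N\in\Sigma}a_NT^N=P_1(T_1)+P_2(T_2)$, where each $P_i$ is zero or an isogeny from $\rho_i$ to $\mu$, and at least one is non-zero. Choose $c\in L^2$ and set $h=c-x$. If each $|h_i|$ is close enough to $\rho_i$, then the expansion $f(c)=\sum f_I(x)h^I$ gives
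$$|f(c)-f(x)-P_1(h_1)-P_2(h_2)|<\mu,$$
and \eqref{isogeq} applies to $h_1$ and $h_2$. Therefore $r_L(f(x))\le\mu$ and $[f(x)]_\mu=P_1w_1+P_2w_2$. This class is non-zero, by our assumption if both $P_i$ are non-zero and by Lemma~\ref{isoglem} otherwise. So $|f(x)|>\mu$ by \eqref{nonzeroeq}.
\end{proof}

\begin{theor}\label{type4th}
(i) If $K/L$ is of type 4, then the numbers $r_L(z)$ with $z\in K\smallsetminus L$ form exactly one equivalence class. We call it the radius of $K/L$.

(ii) Let $\rho$ be normalized. Then $K\mapsto V_\rho(K/L)$ is a bijection from the set of $L$-isomorphism classes of extensions of type 4 whose radius is the class of $\rho$ onto $\bfP(V_\rho)$.
\end{theor}
\begin{proof}
Let $x$ be a generator of $K/L$. Any element of $K\smallsetminus L$ can be moved into $L(x)^a$ without changing its radius or its class. So, by Lemma~\ref{deplem}, any two non-zero classes $w_i\in V_{\rho_i}(K/L)$ satisfy a relation $P_1w_1=P_2w_2$ with isogenies $P_i$ from $\rho_i$ to some $\mu$. In particular, $\rho_1\sim\rho_2$. Conversely, Lemma~\ref{isoglem} for the isogenies $aT$ and $T^p$ shows that the condition $V_\rho(K/L)\ne0$ depends only on the equivalence class of $\rho$. This proves (i).

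Now let $\rho_1=\rho_2=\rho$ be normalized. If $\rho=1$ then $\mu\in|L^\times|$, and after rescaling the relation becomes a non-trivial one over $\wt L[\varphi]$. If $\rho\notin|L^\times|$, then the numbers $\rho^{p^m}$ are distinct modulo the divisible group $|L^\times|$. Hence $P_i=a_iT^{p^m}$ with the same $m$ and with $|a_1|=|a_2|$. Since $\varphi$ is injective, $w_2=bw_1$, where $b^{p^m}=a_1/a_2$. In both cases we see that $V_\rho(K/L)$ is a line.

By \S\ref{classsec}, every line is obtained in this way. If $K$ and $K'$ give the same line, choose $z\in K$ and $z'\in K'$ with the same non-zero class. Then $K\simeq\wh{L(z)^a}\simeq\wh{L(z')^a}\simeq K'$ over $L$, by Lemma~\ref{pertlem}(ii) and \S\ref{classsec}.
\end{proof}

\subsubsection{Endomorphisms}
Let $K/k$ be any one-dimensional extension. If $\phi$ is a non-invertible $k$-endomorphism of $K$, then $K/\phi(K)$ is of type 4 by Lemma~\ref{strictlem}. Its radius is a numerical invariant of the kind anticipated in \cite{Tem}, and it is a complete one.

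\begin{theor}\label{endth}
The radius of $K/\phi(K)$ gives a bijection from the set of double cosets $\Aut_k(K)\,\phi\,\Aut_k(K)$ of non-invertible $k$-endomorphisms onto $\bfR_{>0}/(|K^\times|\rtimes p^\bfZ)$.
\end{theor}
\begin{proof}
The radius depends only on the double coset, and it takes all values by Theorem~\ref{intervalth}. Endomorphisms with the same image differ by an automorphism. So it remains to show that fields $L,L'\in S_{K/k}\smallsetminus\{k,K\}$ are conjugate if $K/L$ and $K/L'$ have the same radius.

Fix a generator $x$ of $K/k$ and set $\rho'=r_{L'}(x)<r_k(x)$. By Theorem~\ref{type4th}(i) there is $z\in K$ with $r_L(z)=\rho'$. Both $r_L(z)$ and $r_L(x)$ are less than $r_k(x)$, so translating $z$ by an element of $L$ we achieve that $|z-x|<r_k(x)$. By Lemma~\ref{pertlem}(ii) we can also assume that $z$ is a generator of $K/k$. Lemma~\ref{pertlem}(i) then provides $\alpha\in\Aut_k(K)$ with $\alpha(z)=x$. We have $r_{\alpha(L)}(x)=\rho'$, and so $\alpha(L)=L'$ by Theorem~\ref{intervalth}.
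\end{proof}

\section{Ramification groups}

\subsection{Basic facts}

\subsubsection{The tilt}
From now on $F=\Cp^\flat$, and $k=\Fp^a\subset F$ is trivially valued. Thus, $F/k$ is one-dimensional and $S_{F/k}$ consists of all complete algebraically closed subfields of $F$. We also use the additive valuation $v$ with $v(p)=1$, and set $|a|=p^{-v(a)}$.

For a closed extension $C$ of $\Cp$, the map $C^\flat\to C$, $y\mapsto y^\sharp$, is multiplicative and surjective, preserves $v$, and is additive modulo $p$ on the valuation ring, see \cite[\S3]{Sch}. Hence for $x,y\in C^\flat$ with $x\ne0$,
\begin{equation}\label{sharpeq}
\min\big(1,v(y/x-1)\big)=\min\big(1,v(y^\sharp/x^\sharp-1)\big).
\end{equation}
For $c\in C$ we write $c^\flat$ for any chosen preimage of $c$.

The group $G$ acts on $F$ compatibly with $\sharp$. For $0\le s\le\infty$ set
$$F_s=F^{G^s},\qquad M_s=\Cp^{G^s}.$$
Then $F_s$ is a perfect analytic field containing $k$, and $F_s^\sharp\subseteq M_s$. We will use without comment the Ax--Sen--Tate theorem \cite{Ax}: for a closed subgroup $H\subseteq G$, the field $(\Qp^a)^H$ is dense in $\Cp^H$.

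\subsubsection{Differents and breaks}
The letters $E,E',\dots$ denote finite extensions of $\Qp$ in $\Qp^a$. We write $e_E$ for the absolute ramification index and $G_E$ for $\Gal(\Qp^a/E)$. Given $E'/E$, let $\pi'$ be a uniformizer of $E'$, and let $\pi''\ne\pi'$ run through its conjugates over the maximal unramified extension of $E$. Set
$$\delta_{E'/E}=\sum_{\pi''}v(\pi''/\pi'-1)=v(\gD_{E'/E})+\frac1{e_{E'}}-\frac1{e_E},\qquad i_{E'/E}=\max_{\pi''}v(\pi''/\pi'-1),$$
where $\gD$ is the different and an empty maximum is $0$. The invariant $\delta$ is additive in towers and vanishes on tame extensions. We abbreviate $\delta_E=\delta_{E/\Qp}$.

For $0<s<\infty$, we say that $E$ is \emph{$s$-bounded} if $G^s$ fixes it pointwise. We need the following standard facts, see \cite[Chapters~III--V]{Ser}, and the appendix of \cite{Del} for non-Galois extensions. The first two express that the Herbrand function of $E'/E$ is $\psi(t)=e_{E'}(t/e_E-\delta_{E'/E})$ from the last break on.
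\begin{itemize}
\item[(R1)] If $E$ is $s$-bounded, then $\delta_E<s$ and $G^u=G_E^{e_E(u-\delta_E)}$ for all $u\ge s$.
\item[(R2)] If $E$ is $s$-bounded, then $E'$ is $s$-bounded if and only if $\delta_{E'}+i_{E'/E}<s$.
\item[(R3)] If $E'/E$ is Galois with group $\Gamma$, then $e_E\delta_{E'/E}=\int_0^\infty(1-1/|\Gamma^t|)\,dt$, and $v(\Tr_{E'/E}w)\ge v(w)+\delta_{E'/E}$ for $w\in E'$.
\item[(R4)] Let $G^{s+}$ be the closure of $\bigcup_{u>s}G^u$. Then $G^s/G^{s+}$ is killed by $p$.
\end{itemize}

\subsection{The fields $F_s$}
In this subsection $0<s<\infty$.

\begin{lem}\label{closedlem}
The field $F_s$ is algebraically closed, and $F_s=\bigcap_{u>s}F_u$.
\end{lem}
\begin{proof}
First, we show that if $z\in F^\circ$ is algebraic over $F_s$, then $z$ is fixed by any $\sigma\in G^u$ with $u>s$. Let $N\subseteq G^s$ be an open normal subgroup fixing $z$, and let $n$ be its index. Given $w\in(\Qp^a)^\circ$ fixed by $N$, let $E'$ be generated by the $G^s$-orbit of $w$ and set $E=(E')^{G^s}$. Then $E'/E$ is Galois with a group $\Gamma$ of order at most $n$. By (R1), the image of $\sigma$ lies in $\Gamma^t\subseteq\Gamma_t$ for $t=e_E(u-s)$. Therefore
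$$v(\sigma w-w)\ge t/e_{E'}\ge(u-s)/n.$$
By continuity this holds for every $w\in\Cp^\circ$ fixed by $N$. Taking $w=(z^{1/p^j})^\sharp$, we obtain $v(\sigma z-z)\ge p^j\min(1,(u-s)/n)$ for all $j$. So $\sigma z=z$.

Thus, $F_s^a\subseteq F_u$ whenever $0<s<u$. It follows that $F_{s+}=\bigcap_{u>s}F_u$ is algebraically closed. The group $G^s$ acts on $F_{s+}$ through $G^s/G^{s+}$, which is torsion by (R4). By the Artin--Schreier theorem, an algebraically closed field of positive characteristic has no non-trivial automorphisms of finite order. Hence $F_{s+}=F_s$.
\end{proof}

\subsubsection{Constructing invariant elements}
So far we do not even know that $F_s\ne k$. The next lemma produces many elements of $F_s$.

\begin{lem}\label{lowerlem}
Let $E$ be $s$-bounded and let $0<b<\min(1,s-\delta_E)$.

(i) There is an $s$-bounded extension $E'/E$ with $\delta_{E'/E}\ge b$.

(ii) For any $c\in E^\times$ there is $y\in F_s$ with $v(y^\sharp/c-1)\ge b$.
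\end{lem}
\begin{proof}
Choose numbers $0<\beta_n<\beta'_n$ for $n\ge0$, such that $\beta_0=b$ and $\sum\beta'_n<\min(1,s-\delta_E)$. Let $E_0/E$ be a tame extension with $e_0=e_{E_0}$ so large that $\beta_0+2/e_0<\beta_0'$. It is $s$-bounded, and $\delta_{E_0}=\delta_E$. Next, choose powers $q_0,q_1,\dots$ of $p$, and set $Q_n=q_0\cdots q_{n-1}$ and $e_n=e_0Q_n$. Taking each $q_n$ large enough in turn, we achieve that for all $n\geq 0$
$$\frac{q_n}{q_n-1}\Big(\beta_n+\frac2{e_n}\Big)<\beta'_n,\qquad Q_n\beta_n\ge b+n.$$
Set $m_n=\lceil e_n\beta_n\rceil+1$. Starting from a uniformizer $\pi_0$ of $E_0$, let $\pi_{n+1}$ be a root of the Eisenstein polynomial
$$f_n(T)=T^{q_n}+\pi_n^{m_n}T-\pi_n,$$
and set $E_{n+1}=E_n(\pi_{n+1})$.

Since $m_n/e_n<1$, the Newton polygon of $f_n(\pi_{n+1}+T)/T$ is a single segment, and all its roots have valuation $m_n/(e_n(q_n-1))$. Hence
$$\delta_{E_{n+1}/E_n}=\frac{m_n-1}{e_n}+\frac1{e_{n+1}}\ge\beta_n,\qquad\delta_{E_{n+1}/E_n}+i_{E_{n+1}/E_n}<\frac{q_n}{q_n-1}\cdot\frac{m_n}{e_n}<\beta'_n.$$
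By (R2) and induction, all $E_n$ are $s$-bounded. Taking $E'=E_1$ proves (i).

The equation $f_n(\pi_{n+1})=0$ gives $v(\pi_{n+1}^{q_n}/\pi_n-1)\ge\beta_n$. So, by \eqref{sharpeq}, the elements $t_n=(\pi_n^\flat)^{Q_n}$ of $F$ satisfy
$$v(t_{n+1}/t_n-1)\ge Q_n\beta_n\ge b+n.$$
They converge to an element $t$ with $v(t^\sharp/\pi_0-1)\ge b$. Any $\sigma\in G^s$ fixes $\pi_n$, hence $v(\sigma\pi_n^\flat/\pi_n^\flat-1)\ge1$ and $v(\sigma t_n/t_n-1)\ge Q_n$. In the limit we obtain that $t\in F_s$.

Finally, write $c=\pi_0^j\sum_{i\ge0}a_i^\sharp\pi_0^i$ with $a_i\in k$ and $a_0\ne0$; here the $a_i^\sharp$ are Teichm\"uller representatives. Since $\sharp$ is additive modulo $p$, the element $y=t^j\sum_{i\ge0}a_it^i$ satisfies (ii).
\end{proof}

\begin{rem}\label{tiltrem}
The lemma shows that a subfield of $\Cp$ of bounded ramification can have a non-trivially valued tilt. On the other hand, it is stated in \cite{SK} that a complete subfield of $\Cp$ is perfectoid as soon as its tilt is not algebraic over $\Fp$. Here is a counter-example that can be checked on its own. Let
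$$\pi_0=p,\qquad\pi_{n+1}^p+\pi_n^{n+1}\pi_{n+1}=\pi_n,\qquad M=\bigcup_n\Qp(\pi_n).$$
The different of the $n$-th step has valuation $(n+1)/p^n$, and these numbers have a finite sum. So $\Omega_{M^\circ/\Zp}$ is non-zero and is killed by a power of $p$. If Frobenius were surjective on $M^\circ/p$, this module would be $p$-divisible. Thus, $\wh M$ is not perfectoid. However, $v(\pi_{n+1}^p/\pi_n-1)>n/p^n$, so the elements $(\pi_n^\flat)^{p^n}$ converge. As in the proof above, their limit is fixed by $\Gal(\Qp^a/M)$. It is therefore an element of valuation 1 in the tilt of $\wh M$.
\end{rem}

\subsubsection{The exact radius}
For uniformizers the approximation of Lemma~\ref{lowerlem} is optimal.

\begin{lem}\label{upperlem}
Let $E$ be $s$-bounded with $e_E>1$ and $s-\delta_E<1$, and let $\pi$ be a uniformizer of $E$. Then $r_{F_s}(\pi^\flat)=|\pi|\,p^{\delta_E-s}$.
\end{lem}
\begin{proof}
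In view of \eqref{sharpeq} and Lemma~\ref{lowerlem}(ii), it suffices to show that no $y\in F_s$ satisfies $v(y^\sharp/\pi-1)\ge s-\delta_E$. Suppose that $y$ does, and fix an integer $n\ge s$. Approximating $(y^{1/p^n})^\sharp\in M_s$ by an algebraic element, we find an $s$-bounded extension $E'/E$ and $z,w\in E'^\circ$ such that
$$\pi=z^{p^n}(1+w),\qquad v(w)\ge s-\delta_E.$$

Let $\pi'$ be a uniformizer of $E'$. The module $\Omega=\Omega_{E'^\circ/\Zp}$ is generated by $d\pi'$ and has annihilator $\gD_{E'/\Qp}$. Writing $a\in E'^\circ$ as a unit times a power of $\pi'$, we see that $da=a'd\pi'$ with $v(a')\ge v(a)-v(\pi')$. So $d\pi=g\,d\pi'$, where
$$v(g)\ge v(\pi)-v(\pi')+\min(n,v(w)).$$
Since $\Omega/(d\pi)=\Omega_{E'^\circ/E^\circ}$, we have $v(\gD_{E'/E})=\min(v(g),v(\gD_{E'/\Qp}))$. As $E/\Qp$ is ramified, $v(\gD_{E'/E})<v(\gD_{E'/\Qp})$, and hence $v(\gD_{E'/E})=v(g)$. Therefore $\delta_{E'/E}\ge\min(n,v(w))\ge s-\delta_E$. This means that $\delta_{E'}\ge s$, which contradicts (R1).
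\end{proof}

\subsection{The Galois correspondence}

\begin{theor}\label{galoisth}
(i) The map $s\mapsto F_s=(\Cp^\flat)^{G^s}$ is an increasing bijection from $[0,\infty]$ onto the set of complete algebraically closed subfields of $\Cp^\flat$. We have $F_0=k$, and $F_s\simeq F$ for $s>0$.

(ii) The subgroup of $G$ acting trivially on $F_s$ is $G^s$.

(iii) For $0<s,u<\infty$, some isometric $k$-automorphism of $F$ takes $F_s$ onto $F_u$ if and only if $u\in p^\bfZ s+\bfQ$.
\end{theor}
\begin{proof}
Let $0<s<\infty$. By repeated use of Lemma~\ref{lowerlem}(i), every $s$-bounded field lies in an $s$-bounded field $E$ with $e_E>1$ and $s-\delta_E<1$. Fix such an $E$ and a uniformizer $\pi$ of $E$. By (R2) for $E/\Qp$, the field $E$ is $u$-bounded for all $u$ close to $s$. So Lemma~\ref{upperlem} gives
\begin{equation}\label{radiuseq}
r_{F_u}(\pi^\flat)=|\pi|\,p^{\delta_E-u}\qquad\text{for all $u\le s$ close enough to $s$}.
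\end{equation}
In particular, $F_u\subsetneq F_s$ for $u<s$. Hence the map in (i) is strictly increasing.

Next, consider the endpoints. The field $F_{0+}=\bigcap_{u>0}F_u$ is closed by Lemma~\ref{closedlem}. Let $\varpi$ be a uniformizer of a ramified tame extension of $\Qp$. By Lemma~\ref{upperlem}, $r_{F_u}(\varpi^\flat)=|\varpi|p^{-u}$ for $0<u<1$. Thus, $r_{F_{0+}}(\varpi^\flat)=|\varpi|=r_k(\varpi^\flat)$, and $F_0=F_{0+}=k$ by Lemma~\ref{strictlem}. At the other end, let $x\in F^\times$. Applying Lemma~\ref{lowerlem}(ii) to an algebraic approximation of $x^\sharp$, we find $u<\infty$ and $y\in F_u$ with $v(y/x-1)\ge1/2$. Doing the same for $x^{1/p^n}$ and raising to the power $p^n$, we see that $\bigcup_{u<\infty}F_u$ is dense in $F$.

Together with Lemma~\ref{closedlem}, this shows that all $F_s$ lie in $S_{F/k}$. Conversely, let $L\in S_{F/k}$ and set $s=\sup\{u: F_u\subseteq L\}$. By (T), $L\subseteq F_u$ for all $u>s$. If $s=0$ or $s=\infty$, then $L=F_s$ by the previous paragraph. Otherwise, Lemma~\ref{closedlem} gives $F_u\subseteq L\subseteq F_s$ for all $u<s$. By \eqref{radiuseq}, $r_L(\pi^\flat)=r_{F_s}(\pi^\flat)>0$. So $L=F_s$ by Lemma~\ref{strictlem} applied to $F/L$. The last claim of (i) follows from Theorem~\ref{intervalth}.

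(ii) The cases $s=0,\infty$ are clear. Let $0<s<\infty$, and let $\sigma\in G$ fix $F_s$. It fixes $k$, so it lies in the inertia group. For any $E$ as above, $i_{E/\Qp}<s-\delta_E<1$ by (R2). Lemma~\ref{lowerlem}(ii) provides $y\in F_s$ with $v(y^\sharp/\pi-1)>i_{E/\Qp}$. Then $v(\sigma\pi/\pi-1)>i_{E/\Qp}$, hence $\sigma\pi=\pi$. Thus, $\sigma$ fixes all $s$-bounded fields, that is, $\sigma\in G^s$.

(iii) By \eqref{radiuseq}, the radius of $F/F_s$ is the class of $p^{-s}$. It remains to apply Theorem~\ref{endth}.
\end{proof}

\begin{rem}
By (ii), the group $G/G^s$ acts faithfully on an algebraically closed field of characteristic $p$, so it is torsion free. This agrees with a result of Abrashkin \cite{Abr} on the corresponding pro-$p$ quotients.
\end{rem}

\section{Untilts}

\subsection{Classification}

\subsubsection{Reduction to extensions of $\Cp$}\label{reductionsec}
For a perfectoid field $C_0$, tilting is an equivalence between perfectoid fields over $C_0$ and over $C_0^\flat$. It preserves the value group and the residue field, and $C$ is algebraically closed if and only if $C^\flat$ is, see \cite[\S3 and Theorem~5.2]{Sch}.

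So an untilt of $F$ is a closed field. We normalize its valuation by $v(p)=1$. Then it contains $\Cp$, the embedding is unique up to $G$, and topological isomorphisms of untilts are isometric. Thus, we have to find the closed extensions $C/\Cp$ which are untilts, and to classify them up to $\Cp$-isomorphism and twisting by $G$.

Let $C/\Cp$ be a closed extension. A one-dimensional extension of $k$ is a completed algebraic closure of a field $k((t))$. Hence \emph{$C$ is an untilt of $F$ if and only if $C^\flat/k$ is one-dimensional}. Furthermore, tilting gives a bijection $S_{C/\Cp}\to S_{C^\flat/F}$, and for $x\in C^\flat$ and $C'\in S_{C/\Cp}$ we have $x\in C'^\flat$ if and only if $x^\sharp\in C'$. So $x$ is a generator of $C^\flat/F$ if and only if $x^\sharp$ is a generator of $C/\Cp$.

\subsubsection{Classes of finite conductor}
The group $G$ acts semilinearly on $V_\rho=V_\rho(\Cp)$. We say that a class has \emph{finite conductor} if it is represented by a sequence in $M_s$ for some $s<\infty$. These classes form a subgroup $V_\rho^\fin$. Note that $\bigcup_{s<\infty}M_s$ contains $\Qp^a$ and so is dense in $\Cp$. Therefore, if $z$ has radius $\rho$ in an immediate extension of $\Cp$, then
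\begin{equation}\label{fineq}
[z]_\rho\in V_\rho^\fin\iff\dist(z,M_s)=\rho\ \text{ for some }s<\infty.
\end{equation}

\begin{exam}\label{explicitexam}
For any $\rho>0$, choose elements $a_j$ of the maximal tame extension of $\Qp$ such that $|a_j|$ tends to $\rho$ and $v(a_{j+1})-v(a_j)>p^{2-2j}$. Let $\zeta_j$ be a root of unity of order $p^{j^2}$. We claim that the class of the $\rho$-Cauchy sequence $c_n=\sum_{j=1}^na_j\zeta_j$ does not lie in $V_\rho^\fin$.

Indeed, given $0<s<\infty$, take $n$ with $(n-1)^2\ge s$. Then $G^s$ contains an element $\sigma$ with cyclotomic character $1+p^{(n-1)^2}$. It fixes $c_{n-1}$ and $a_n$, and multiplies $\zeta_n$ by a root of unity of order $p^{2n-1}$. Hence for all $c\in M_s$ and $m\ge n$,
$$|c_m-c|=|c_n-c|\ge|\sigma c_n-c_n|>|a_{n+1}|>\rho.$$
So there is no $\rho$-limit in $\Qp^a$, hence none in $\Cp$, and the claim follows from \eqref{fineq}.
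\end{exam}

\begin{theor}\label{untiltth}
(i) The untilts of $\Cp^\flat$ are $\Cp$ and the extensions $C=\wh{\Cp(z)^a}$ of type 4 such that $[z]_\rho\notin V_\rho^\fin$, where $\rho=r_{\Cp}(z)$. This condition does not depend on the generator $z$.

(ii) For normalized $\rho$, the group $V_\rho^\fin$ is a proper $D_\rho$-subspace of $V_\rho$. Let $R$ be a set of normalized representatives of $\bfR_{>0}/(p^\bfQ\rtimes p^\bfZ)$. Then $C\mapsto V_\rho(C/\Cp)$, where $\rho\in R$ represents the radius of $C/\Cp$, induces a bijection
$$\{\text{untilts of $\Cp^\flat$ other than $\Cp$}\}/\!\simeq\ \ \longrightarrow\ \ \coprod_{\rho\in R}\big(\bfP(V_\rho)\smallsetminus\bfP(V_\rho^\fin)\big)/G.$$
Here $\simeq$ denotes isomorphism of topological fields.
\end{theor}
\begin{proof}
Let $C\supsetneq\Cp$ be an untilt. Then $C^\flat/k$ is one-dimensional, so $C^\flat/F$ is of type 4 by Lemma~\ref{strictlem}. By \S\ref{reductionsec}, $C/\Cp$ is of type 4 too.

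Now let $C/\Cp$ be any extension of type 4, and let $z$ be a generator of radius $\rho$. After a translation we can assume that $p^{-1/2}|z|<\rho$. The element $x=z^\flat$ is a generator of $C^\flat/F$. By \eqref{sharpeq},
$$|x-y|=|z-y^\sharp|\qquad\text{for all }y\in F.$$
In particular, $r_F(x)=\rho$. We claim that for $0<s<\infty$
\begin{equation}\label{compareeq}
r_{F_{s+1}}(x)\le\dist(z,M_s)\le r_{F_s}(x).
\end{equation}
The second inequality holds because $F_s^\sharp\subseteq M_s$. For the first one, let $c\in M_s$ be algebraic over $\Qp$. If $|c|\ne|z|$ then $|z-c|\ge|x|\ge r_{F_{s+1}}(x)$. Assume that $|c|=|z|$. Since $\delta_{\Qp(c)}<s$, Lemma~\ref{lowerlem}(ii) provides $y\in F_{s+1}$ with $|y^\sharp-c|\le p^{-1/2}|z|<\rho$. Then $|x-y|=|z-y^\sharp|=|z-c|$, and the claim follows.

By Corollary~\ref{towercor} and Theorem~\ref{galoisth}(i), the extension $C^\flat/k$ is one-dimensional if and only if $r_{F_s}(x)>\rho$ for all $s<\infty$. By \eqref{compareeq} and \eqref{fineq}, this happens if and only if $[z]_\rho\notin V_\rho^\fin$. This proves (i).

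Every non-zero element of the line $V_\rho(C/\Cp)$ is the class of a generator. So (i) implies that the subgroup $V_\rho^\fin$ contains each line that it meets non-trivially, and hence is a subspace. It is proper by Example~\ref{explicitexam}. The bijection now follows from Theorem~\ref{type4th} and \S\ref{reductionsec}, because twisting the embedding $\Cp\to C$ by $G$ moves the line through its $G$-orbit.
\end{proof}

\begin{cor}
The field $\Cp^\flat$ has continuum many pairwise non-isomorphic untilts. So does any non-trivially valued closed field $F'$ of characteristic $p$ with a countable dense subset.
\end{cor}
\begin{proof}
The field $F'$ contains a topological copy of $F$, so every untilt of $F$ embeds into an untilt $C'$ of $F'$. Hence every $\rho>0$ occurs as $r_{\Cp}(z)$ with $z$ in some $C'$. Each $C'$ has a countable dense subset, and the radius is locally constant outside $\Cp$. So only countably many radii occur in a given $C'$. There are no more than continuum many untilts, since each is a separable complete metric field.
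\end{proof}

\begin{rem}
Unlike endomorphisms, untilts cannot be classified by Borel numerical invariants, even when the radius is fixed. In this sense the doubts expressed in \cite{Tem} are justified. Indeed, $V_\rho$ is the quotient of the Polish group $A=\varprojlim_{\rho'>\rho}\Cp/\{c:|c|\le\rho'\}$ by the dense image of $\Cp$. The elements that define untilts form the complement $U$ of the closures of the images of $M_1,M_2,\dots$, and this is a dense $G_\delta$ set. A Borel function $U\to\bfR$ depending only on the untilt is invariant under $\Cp$, so it is constant on a comeager set by \cite[Theorem~8.46]{Kec}. But each isomorphism class is a countable union of $G$-orbits, because untilts have countable dense subsets. These orbits are compact and $A$ is not locally compact, so each class is meager.
\end{rem}

\subsection{Points of the curve}

\subsubsection{Additive characters}
To locate the untilts on $X$ we need an analogue for $G^s$ of a theorem of Tate.

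\begin{lem}\label{tatelem}
Let $0<s<\infty$ and $z\in\Cp$. If $\eta(\sigma)=\sigma z-z$ lies in $\Zp$ for all $\sigma\in G^s$, then $\eta=0$.
\end{lem}
\begin{proof}
The map $\eta\colon G^s\to\Zp$ is a continuous homomorphism. We claim that for $u>s$
\begin{equation}\label{cfteq}
p\,\eta(G^u)\subseteq\eta\big(G^{u+\min(1,u-s)}\big),\qquad\text{with equality if }u\ge s+1.
\end{equation}
It suffices to check this modulo $p^n$ for each $n$. The character $\eta\bmod p^n$ extends to $G_E$ for some $s$-bounded $E$. By (R1) and local class field theory \cite[Chapter~XV, \S2]{Ser}, the image of $G^u$ in $G_E^{\rm ab}$ is $U^\lambda=\{a\in E:v(a-1)\ge\lambda\}$, where $\lambda=u-\delta_E>u-s$. The claim follows since $(U^\lambda)^p\subseteq U^{\lambda+\min(1,\lambda)}$, with equality for $\lambda>1$.

Suppose that $\eta\ne0$. By (R4), $\eta(G^u)\ne0$ for some $u>s$, and by \eqref{cfteq} this then holds for all finite $u>s$. Replacing $s$ by $s+1$ and dividing $z$ by a power of $p$, we can assume that $\eta(G^{s+j})=p^j\Zp$ for all integers $j\ge0$.

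Choose $z'\in\Qp^a$ fixed by $\ker(\eta)$ with $v(z-z')>2$. It is fixed by $N=\eta^{-1}(p^n\Zp)$ for some $n\geq1$. Take a finite Galois extension $E''/\Qp$ containing $z'$ such that $G_{E''}\cap G^s\subseteq N$, and set $E'=(E'')^N$ and $E=(E'')^{G^s}$. Then $z'\in E'$ and $\Gal(E'/E)=G^s/N$ is cyclic of order $p^n$. For $s\le u\le s+j$, the image of $G^u$ in this group has order at least $p^{n-j}$. So (R1) and (R3) give
$$\delta_{E'/E}\ge\sum_{j=1}^n(1-p^{j-n})>n-2.$$
Choose $\gamma\in G^s$ with $\eta(\gamma)=1$. Then $\gamma z'-z'=1+w$ with $v(w)>2$, and taking traces we obtain $0=p^n+\Tr_{E'/E}(w)$. But $v(\Tr_{E'/E}w)>n$ by (R3), a contradiction.
\end{proof}

\subsubsection{Closed points}
The multiplicative group $1+F^{\circ\circ}$ is a $\Qp$-vector space. By \cite[\S2.3 and \S6.5]{FF18}, its lines are in a $G$-equivariant bijection with the closed points of $X$. If $\xi$ corresponds to the line spanned by $\epsilon$, then its residue field $C_\xi$ comes with an identification $C_\xi^\flat=F$, defined up to Frobenius, under which $\epsilon$ is a compatible system of $p$-power roots of unity in $C_\xi$. The \emph{canonical point} $\xi_0$ is the one given by $F=\Cp^\flat$. Its line is the kernel of the $\Qp$-linear equivariant map $1+F^{\circ\circ}\to\Cp$, $\epsilon\mapsto\log\epsilon^\sharp$.

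\begin{theor}\label{curveth}
Let $\xi\ne\xi_0$ be a closed point of $X$. There is a least $s=s(\xi)\in(0,\infty]$ such that $G^s$ fixes $\xi$, and the tilt of the extension $C_\xi/\Cp$ is $F/F_{s(\xi)}$. In particular, $C_\xi\simeq\Cp$ if and only if the stabilizer of $\xi$ contains no $G^s$ with $s<\infty$.
\end{theor}
\begin{proof}
Let $\epsilon$ span the line of $\xi$. We claim that for $s>0$ the group $G^s$ fixes $\xi$ if and only if $\epsilon\in F_s$. Only the direct implication for $s<\infty$ needs a proof. So, let $\sigma\epsilon=\epsilon^{\chi(\sigma)}$ for $\sigma\in G^s$. Since $\sigma$ preserves $|\epsilon-1|$, we have $\chi(\sigma)\in\Zp^\times$. As $\xi\ne\xi_0$, the element $\ell=\log\epsilon^\sharp\in\Cp$ is non-zero, and $\sigma\ell=\chi(\sigma)\ell$. Set $z=\log\ell$, using the branch with $\log p=0$. Then $\sigma z-z=\log\chi(\sigma)\in\Zp$, and Lemma~\ref{tatelem} shows that $\chi$ has finite image. Hence $\epsilon$ is algebraic over $F_s$, and $\epsilon\in F_s$ by Lemma~\ref{closedlem}.

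The tilt of the subfield $\Cp\subseteq C_\xi$ is the completed algebraic closure of $\Fp((\epsilon-1))$, that is, $\wh{k(\epsilon)^a}$. By Theorem~\ref{galoisth} this field is $F_s$ for a unique $s>0$, which is the least $s$ with $\epsilon\in F_s$. Finally, $C_\xi\simeq\Cp$ if and only if $\Qp^a$ is dense in $C_\xi$, and this means that $F_s=F$.
\end{proof}

\end{document}
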